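\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath,bm}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\ETA{\bm{\eta}}
\DeclareMathOperator{\rad}{rad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{Hzero}{Assumption (H0)}
\newtheorem*{Hone}{Assumption (H1)}
\numberwithin{equation}{section}

\begin{document}
\title[Fully coupled FBSDEs with rough drivers]{Fully coupled forward-backward stochastic differential equations with rough drivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully coupled forward-backward stochastic differential equations (FBSDEs) in which a geometric rough path drives both equations through vector fields depending on both components. The decoupling field solves a quasilinear parabolic system whose transport noise depends on the solution.

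For smooth coefficients and a non-degenerate diffusion, we prove existence, uniqueness and stability on every time horizon and in all dimensions, with no smallness or monotonicity condition. The driver satisfies a pathwise condition which holds for all $1/2$-H\"older rough paths and for almost every Brownian path, and whose growth rate is optimal. As an application, we obtain global pathwise classical solutions and a Wong--Zakai theorem for the corresponding systems of stochastic partial differential equations (SPDEs).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $W$ be a $d$-dimensional Brownian motion and let $\ETA$ be a deterministic geometric rough path over $\R^M$. This paper concerns the following FBSDE for $(X_t,Y_t,Z_t)\in\R^d\times\R^N\times\R^{N\times d}$:
\begin{equation}\label{e:FBSDE}
\left\{\begin{aligned}
X_t&=x+\int_{t_0}^t b(r,X_r,Y_r,Z_r)dr+\int_{t_0}^t h(X_r,Y_r)d\ETA_r+\int_{t_0}^t\sigma(r,X_r,Y_r)dW_r,\\
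Y_t&=\varphi(X_T)+\int_t^T f(r,X_r,Y_r,Z_r)dr+\int_t^T g(X_r,Y_r)d\ETA_r-\int_t^T Z_rdW_r.
\end{aligned}\right.
\end{equation}
With $a:=\sigma\sigma^\top$, the ansatz $Y_t=u(t,X_t)$ leads to the system
\begin{equation}\label{e:PDE}
-du=\Big[\tfrac12a(t,x,u):D^2u+Du\,b+f\Big]dt+\big[Du\,h(x,u)+g(x,u)\big]d\ETA,\qquad u(T)=\varphi,
\end{equation}
where $b$ and $f$ are evaluated at $(t,x,u,Du\,\sigma)$. We prove in Theorem~\ref{thm:main} that both equations are globally well posed when $a$ is uniformly elliptic and
\begin{equation}\label{e:cond}
\sup_{t\in[0,T]}\ \sum_{k=1}^n4^k\|\ETA\|^2_{[t,t+4^{-k}]}=o(n\log n)\quad\text{as }n\to\infty,
\end{equation}
where $\|\ETA\|_J$ is the homogeneous $p$-variation on $J$. The left-hand side is $O(n)$ for $1/2$-H\"older rough paths and for almost every Brownian path. The theorem becomes false if $o$ is replaced by $O$.

\subsection{Motivations and literature review}
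Equation \eqref{e:FBSDE} lies at the intersection of two problems.

\medskip
(a) The first is the solvability of coupled FBSDEs on long intervals. Even for $h=g=0$, Lipschitz coefficients guarantee a solution only for small $T$ (Antonelli \cite{Ant}). For non-degenerate $\sigma$, global solvability is due to Ma--Protter--Yong \cite{MPY} and Delarue \cite{Del02,Del03}, and it rests on a gradient estimate for the decoupling field. With a second Brownian motion in the role of $\ETA$, Pardoux--Peng \cite{PP} treated the decoupled case, and Peng--Shi \cite{PS} solved a class of coupled doubly stochastic systems under monotonicity. We are not aware of a counterpart of the non-degenerate theory for a Young, Brownian or rough driver.

\medskip
(b) The second is global regularity for parabolic equations with transport noise. For scalar equations, Buckdahn et al.\ \cite{BKMZ} constructed local classical solutions with general gradient noise. Their global theory requires the transporting field to be independent of $u$. Hocquet--Neam\c tu \cite{HN} developed a local theory of quasilinear rough evolution equations. Agresti--Sauerbrey--Veraar \cite{ASV} obtained H\"older estimates and global regular solutions for quasilinear SPDEs by removing a smooth transport noise with its stochastic flow. Scalar equations in conservation form also have a theory of entropy solutions (see Gess--Souganidis \cite{GS}). In \eqref{e:PDE} the unknown is a vector, there is no conservation form or comparison principle, and the transporting field $h(x,u(t,x))$ is only as regular as $u$.

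\medskip
Backward equations with rough drivers were introduced by Diehl--Friz \cite{DF} for $N=1$. Young drivers were considered by Diehl--Zhang \cite{DZ}, and nonlinear Young drivers by Song--Zhang--Zhang \cite{SZZ}. For rough systems, Liang--Tang \cite{LT} assumed smallness or a special structure of $g$, while Friz et al.\ \cite{FSZZ} proved well-posedness conditionally on a uniform bound for $Y$. Forward-backward systems appear in Becherer--Friz--Sun \cite{BFS}, with a forward diffusion that is solved first, and in the maximum principle of Friz et al.\ \cite{FHTZ}, with affine adjoint equations along a given state process.

\medskip
Full coupling brings three difficulties.

(i) A Brownian driver is critical. In time $r^2$ the diffusion smooths over a distance $r$, while the noise displaces the level sets of $u$ relative to each other by a distance $Kr$, where $K\approx r^{-1}\|\ETA\|_{[t,t+r^2]}$. This ratio does not become small as $r\to0$.

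(ii) The rough terms can be removed by a flow acting on $(x,y)$, as in Kunita's method of characteristics \cite{Kun}. However, the image of the graph of $u$ is known to be a graph only for a time depending on $\|Du\|_\infty$, which is the quantity to be estimated.

(iii) The transformed equations have quadratic terms in $Z$ without any useful structure, and their forward diffusion depends on $Z$ and may degenerate.

\medskip
We overcome these difficulties by proving that the oscillation of $u$ contracts by a factor $1-e^{-CK^2}$, even if the transformed graph folds (Proposition~\ref{prop:osc}). Suppose that $Y$ starts near the boundary of a ball containing the range of $u$. Then $Y$ has small quadratic variation, so the transformed forward process is close to a Brownian motion with constant covariance. This forces $u$ to stay near the initial value of $Y$ on more than half of a fixed cylinder, which cannot happen for two distant values. Shrinking a ball around the range of a system goes back to Caffarelli \cite{Caf}. Our occupation estimate combines positivity with a weak $L^1$ bound, as in Allard \cite{All} and De Philippis--Rindler \cite{DPR}. As in \cite{SZZ}, we bound $Y$ by a backward iteration over short intervals in place of a comparison argument.

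\medskip
Section~\ref{sec:local} defines solutions and develops the local theory. The a priori estimates and the main theorem are in Section~\ref{sec:global}. Section~\ref{sec:driver} treats stability and the optimality of \eqref{e:cond}, and Section~\ref{sec:SPDE} gives the application to SPDEs. Appendix~\ref{app} contains the linear estimates.

\subsection{Notations}
\begin{itemize}
\item \emph{Constants:} $A\lesssim B$ means $A\le CB$. Unless stated otherwise, $C$ and $c$ depend only on the dimensions, $T$, $p$, the coefficients, $\varphi$, and a bound for the H\"older norm of $\ETA$.

\item \emph{Probability space:} We use the augmented filtration of $W$, and $\E_t$ is the conditional expectation at time $t$.

\item \emph{Spaces of functions:} $C_b^k$ and $C_b^{5/2}$ are the usual spaces of bounded functions of the space variable. The spaces $C^{1/4,1/2}$ and $C^{5/4,5/2}$ are parabolic H\"older spaces, with the time exponent first. The operator $A:D^2$ acts on each component.

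\item \emph{Sets:} $B_r(x)$ is a closed ball, $Q_r(t,x):=[t,t+r^2]\times B_r(x)$, and $|\Gamma|$ is the Lebesgue measure of $\Gamma$. For a bounded $E\subset\R^N$, $\rad E$ is the smallest radius of a closed ball containing $E$.

\item \emph{Drivers:} A weakly geometric rough path is viewed as a path in the step-two free nilpotent group, with the Carnot--Carath\'eodory distance $d_{\rm cc}$ \cite{FV}. It is extended as a constant after $T$. Its $p$-variation $\|\ETA\|_J$ for this distance is subadditive over adjacent intervals.
\end{itemize}

\section{Flow transformation and local theory}\label{sec:local}

The following assumption is in force throughout the paper.

\begin{Hzero}\leavevmode
\begin{enumerate}
\item $\ETA$ is a weakly geometric $1/p$-H\"older rough path for some $p\in(2,3)$.
\item $b,f,\sigma$ are deterministic and smooth, and their derivatives of every positive order are bounded. Moreover, $b(\cdot,\cdot,0,0)$, $f(\cdot,\cdot,0,0)$ and $\sigma$ are bounded, and $a\ge\lambda I$ for some $\lambda>0$.
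\item $h,g,\varphi$ belong to $C_b^\infty$.
\end{enumerate}
\end{Hzero}

\subsection{Notions of solution}
Write $U=(x,y)$ and $V:=(h,-g)$. For $s,t\in[0,T]$, let $\Phi_{t,s}=(\Phi^1_{t,s},\Phi^2_{t,s})$ send the value at time $t$ of a solution of $dU=V(U)d\ETA$ to its value at time $s$. We use the following standard facts \cite[Chapters 10 and 11]{FV}. These maps are smooth diffeomorphisms of $\R^d\times\R^N$ with $\Phi_{s,r}\circ\Phi_{t,s}=\Phi_{t,r}$. For every interval $J$,
\begin{equation}\label{e:eps}
\eps(J):=\sup_{s,t\in J}\|\Phi_{t,s}-\mathrm{id}\|_{C_b^5}\lesssim\|\ETA\|_J\lesssim|J|^{1/p}.
\end{equation}
Finally, $\Phi_{t,s}-\mathrm{id}\in C_b^5$ depends continuously on $\ETA$, uniformly in $(s,t)$.

For $z\in\R^{N\times d}$ set
\[
\mu:=\binom{b(t,x,y,z)}{-f(t,x,y,z)},\qquad\Sigma:=\binom{\sigma(t,x,y)}{z},\qquad\mathcal L_{t,z}G(U):=DG(U)\mu+\tfrac12\Sigma\Sigma^\top:D^2G(U).
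\]
If $s,t\in J$ and $\eps=\eps(J)\le1$, then
\begin{equation}\label{e:basic}
|\mathcal L_{t,z}\Phi_{t,s}|\lesssim1+|y|+|z|+\eps|z|^2,\qquad|D\Phi_{t,s}\Sigma-\Sigma|\lesssim\eps(1+|z|).
\end{equation}
We interpret \eqref{e:FBSDE} through the flow transformation, which is also the basis of \cite{DF,LT}.

\begin{definition}\label{def:FBSDE}
A solution of \eqref{e:FBSDE} consists of a continuous adapted process $U=(X,Y)$ with $Y$ bounded, and a progressive process $Z$ with $\int_{t_0}^T|Z_t|^2dt<\infty$ a.s., such that $X_{t_0}=x$, $Y_T=\varphi(X_T)$, and for some $s\in[0,T]$,
\begin{equation}\label{e:def}
d\big[\Phi_{t,s}(U_t)\big]=\mathcal L_{t,Z_t}\Phi_{t,s}(U_t)dt+D\Phi_{t,s}(U_t)\Sigma(t,U_t,Z_t)dW_t.
\end{equation}
\end{definition}

For $G\in C^{1,2}$ put $G_t^s:=G(t,\cdot)\circ\Phi_{t,s}$. It\^o's formula and the chain rule give
\begin{equation}\label{e:Ito}
\begin{aligned}
d\big[G_t^s(U_t)\big]&=\mathcal A^sG(t,U_t,Z_t)dt+DG_t^s(U_t)\Sigma\,dW_t,\\
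\mathcal A^sG(t,U,z)&:=(\partial_tG)(t,\Phi_{t,s}(U))+\mathcal L_{t,z}G_t^s(U).
\end{aligned}
\end{equation}
Taking $G=\Phi_{s,s'}$ shows that \eqref{e:def} then holds for every $s$. If $\ETA$ is the canonical lift of an absolutely continuous path $\eta$, then $\partial_t\Phi_{t,s}=-D\Phi_{t,s}V\dot\eta_t$, and \eqref{e:def} is equivalent to the usual meaning of \eqref{e:FBSDE}.

We turn to \eqref{e:PDE}. Fix a small dimensional constant $c_0>0$. We call an interval $J$ \emph{short for $u$} if $\eps(J)(1+\sup_{t\in J}\|Du(t)\|_\infty)\le c_0$. In this case, for $s,t\in J$, the map $\pi_t(x):=\Phi^1_{t,s}(x,u(t,x))$ is a diffeomorphism of $\R^d$. The formula
\[
v(t,\pi_t(x)):=\Phi^2_{t,s}(x,u(t,x))
\]
defines the \emph{transform of $u$ based at $s$}. Thus $\Phi_{t,s}$ maps the graph of $u(t)$ onto that of $v(t)$. We have $v(s)=u(s)$ and $\|Dv(t)\|_\infty\le2\|Du(t)\|_\infty+1$. A bound in $C_b^2$ or $C_b^{5/2}$ for either of $u(t),v(t)$ gives one for the other.

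Let $G(t,x,y):=y-v(t,x)$. The identity $\mathcal A^sG(t,U,z)=0$ at $U=(x,u(t,x))$, $z=Du\,\sigma$ reads
\begin{equation}\label{e:v}
\partial_tv+A:D^2v+F=0\quad\text{at }(t,\tilde x):=(t,\pi_t(x)),
\end{equation}
where
\[
A:=\tfrac12\tilde\sigma\tilde\sigma^\top,\qquad\tilde\sigma:=D\Phi^1_{t,s}\Sigma,\qquad F:=Dv\,\mathcal L_{t,z}\Phi^1_{t,s}-\mathcal L_{t,z}\Phi^2_{t,s}.
\]
Here $U=\Phi_{s,t}(\tilde x,v)$ and $Du=M_2M_1^{-1}$, where $\binom{M_1}{M_2}:=D\Phi_{s,t}(\tilde x,v)\binom{I}{Dv}$. Hence $A$ and $F$ are given functions of $(t,\tilde x,v,P)$, evaluated at $P=Dv$ and defined whenever $\eps(J)(1+|P|)\le4c_0$. By \eqref{e:basic},
\begin{equation}\label{e:AF}
|A-\tfrac12a(t,\tilde x,v)|\lesssim\eps(J)(1+|P|),\qquad|F|\lesssim(1+|v|+|P|)(1+|P|).
\end{equation}
For bounded $(v,P)$, the functions $A,F$ and their first derivatives in $(\tilde x,v,P)$ are bounded, Lipschitz in these variables, and $1/p$-H\"older in $t$, by \eqref{e:eps}.

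\begin{definition}\label{def:PDE}
A function $u$ is a \emph{classical solution} of \eqref{e:PDE} on $[t_0,T]$ if $u(T)=\varphi$, the map $t\mapsto u(t)$ is continuous in $C_b^2$ and bounded in $C_b^{5/2}$, and $[t_0,T]$ is a finite union of closed intervals, short for $u$, on each of which some transform of $u$ is a $C^{1,2}$ solution of \eqref{e:v}.
\end{definition}

For a piecewise $C^1$ driver, the chain rule shows that such a function solves \eqref{e:PDE} in the usual sense.

\begin{lemma}\label{lem:exist}
Let $u$ be a classical solution on $[t_0,T]$. From every initial point $(t_1,x)\in[t_0,T]\times\R^d$, \eqref{e:FBSDE} has a solution with
\begin{equation}\label{e:FK}
Y_t=u(t,X_t),\qquad Z_t=Du(t,X_t)\sigma(t,X_t,Y_t).
\end{equation}
Moreover, on every interval short for $u$, every transform of $u$ is a $C^{1,2}$ solution of \eqref{e:v}.
\end{lemma}

\begin{proof}
On an interval from Definition~\ref{def:PDE}, consider $d\tilde X=\mathcal L_{t,z}\Phi^1_{t,s}dt+\tilde\sigma dW$, with the coefficients evaluated at $U=\Phi_{s,t}(\tilde X,v(t,\tilde X))$ and $z=Du\,\sigma$. They are bounded and Lipschitz in $\tilde X$, so this equation has a unique strong solution. By \eqref{e:v}, the process $v(t,\tilde X_t)$ has drift $\mathcal L_{t,z}\Phi^2_{t,s}$. Its diffusion coefficient is $Dv\,\tilde\sigma=D\Phi^2_{t,s}\Sigma$, because the columns of $\Sigma$ are tangent to the graph of $u(t)$. This proves \eqref{e:def}, and concatenation gives the first assertion.

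Now let $v$ be a transform based at $s$ on a short interval $J$. Let $v'$, based at $s'$ on $J'$, be one of those in Definition~\ref{def:PDE}. For $t\in J\cap J'$, the graph of $v(t)$ is the image of that of $v'(t)$ under the fixed diffeomorphism $\Phi_{s',s}$. Hence $v$ is $C^{1,2}$ there, by the inverse function theorem. For $G=y-v(t,x)$, the process $G^s_t(U_t)$ vanishes along all the solutions just constructed. Its drift in \eqref{e:Ito} is continuous, so it vanishes at every initial point. This is \eqref{e:v}. That equation also shows that the one-sided time derivatives agree at the endpoints of the intervals $J'$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $u$ be a classical solution on $[t_0,T]$. Every solution of \eqref{e:FBSDE}, with a possibly random initial value, satisfies \eqref{e:FK} and is determined by its initial value. In particular, classical solutions are unique.
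\end{proposition}

\begin{proof}
Let $J$ be short for $u$, let $v$ be the transform based at its right endpoint $s$, and suppose that $Y_s=u(s,X_s)$. In this proof constants may depend on $\|Y\|_\infty$ and $\sup_t\|u(t)\|_{C_b^2}$, but not on $J$. Write $\eps=\eps(J)$, $G=y-v(t,x)$, and
\[
\tilde X_t:=\Phi^1_{t,s}(U_t),\qquad\Delta_t:=G_t^s(U_t),\qquad\zeta_t:=DG_t^s(U_t)\Sigma(t,U_t,Z_t).
\]
The point $U_t^\circ:=\Phi_{s,t}(\tilde X_t,v(t,\tilde X_t))$ lies on the graph of $u(t)$, and $|U_t-U^\circ_t|\lesssim|\Delta_t|\lesssim1$. Let $z_t^\circ$ be the value of $Du\,\sigma$ at this point. Both $\mathcal A^sG$ and $DG^s_t\Sigma$ vanish at $(t,U_t^\circ,z_t^\circ)$. They are therefore $O(|\Delta_t|)$ at $(t,U_t,z_t^\circ)$, since in both cases the derivatives of $v$ are evaluated at $\tilde X_t$.

Next, $D_yG_t^s=I+O(\eps)$ and $D^2_{yy}G_t^s=O(\eps)$. For small $\eps$ it follows that
\[
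|Z_t-z_t^\circ|\lesssim|\zeta_t|+|\Delta_t|,\qquad|\mathcal A^sG(t,U_t,Z_t)|\lesssim|\Delta_t|+|\zeta_t|+\eps|\zeta_t|^2.
\]
If $|J|$ is small enough, the drift of $|\Delta_t|^2$ is thus at least $\frac12|\zeta_t|^2-C|\Delta_t|^2$. So $e^{Ct}|\Delta_t|^2$ is a bounded submartingale which vanishes at $s$, and $\Delta=0$, $\zeta=0$ on $J$. Backward induction from $T$ gives \eqref{e:FK}. On each $J$ the process $\tilde X$ then solves the Lipschitz equation in Lemma~\ref{lem:exist}, which proves uniqueness. Finally, $u(t,x)$ is the initial value of $Y$ for the solution started at $(t,x)$, so $u$ is unique.
\end{proof}

\subsection{Local existence and continuation}

\begin{lemma}\label{lem:local}
For every $m>0$ there is $\delta>0$ with the following property. If $s\in(0,T]$ and $\|\psi\|_{C_b^{5/2}}\le m$, then there is a classical solution on $J=[(s-\delta)^+,s]$ with terminal value $\psi$ at time $s$, and $\sup_J\|u(t)\|_{C_b^{5/2}}\le C(m)$.
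\end{lemma}

\begin{proof}
We solve \eqref{e:v} with base $s$. Put $\|w\|_*:=\|w\|_{C^{1/4,1/2}}+\|Dw\|_{C^{1/4,1/2}}$ on $J\times\R^d$, and
\[
\mathcal K:=\{w:\ w(s)=\psi,\ \|w-\psi\|_*\le1\}.
\]
For small $\delta$ and $w\in\mathcal K$, the coefficients $A[w],F[w]$ obtained by inserting $(w,Dw)$ are well defined, and $A[w]$ is uniformly elliptic by \eqref{e:AF}. They are bounded Lipschitz maps from $\mathcal K$ to $C^{1/4,1/2}$, since $1/p>1/4$.

Let $Sw$ solve $\partial_tv+A[w]:D^2v+F[w]=0$ with $v(s)=\psi$. By (L2) in Appendix~\ref{app},
\[
\|Sw\|_{C^{5/4,5/2}}\le C(m),\qquad\|Sw-Sw'\|_{C^{5/4,5/2}}\le C(m)\|w-w'\|_*.
\]
By interpolation, a function $w$ vanishing at time $s$ satisfies $\|w\|_*\lesssim\delta^{1/4}\|w\|_{C^{5/4,5/2}}$. Hence $S$ is a contraction of $\mathcal K$ for small $\delta$. Applying $\Phi_{s,t}$ to the graph of its fixed point gives $u(t)$, after decreasing $\delta$ if necessary.
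\end{proof}

\begin{proposition}\label{prop:cont}
If $u$ is a classical solution on $[t_0,T]$ with $\sup_t\|u(t)\|_{C_b^1}\le L$, then $\sup_t\|u(t)\|_{C_b^{5/2}}\le C(L)$.
\end{proposition}

\begin{proof}
For $t$ near $T$, use Lemma~\ref{lem:local} and uniqueness. For the other times $t$, let $v$ be the transform based at $t$ on $[t,t+\rho^2]$, where $\rho=\rho(L)$ is small. In Lemma~\ref{lem:exist}, $\tilde X$ has bounded coefficients and $v(\cdot,\tilde X)$ has bounded drift. Since $v$ is Lipschitz in space, taking expectations gives $|v(r,x)-v(r',x)|\le C(L)|r-r'|^{1/2}$.

By \eqref{e:AF}, for small $\rho$ the rescaled estimate (L1) applies on every $Q_\rho(t,x)$. It bounds $Dv$ in $C^{1/4,1/2}(Q_{\rho/2}(t,x))$, and hence also the coefficients of \eqref{e:v}. The interior estimate in (L2) now bounds $v(t)=u(t)$ in $C_b^{5/2}$.
\end{proof}

\section{FBSDEs on an arbitrary time horizon}\label{sec:global}

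In this section we add the following assumption. Constants may also depend on the rate in it.

\begin{Hone}
The rough path $\ETA$ satisfies \eqref{e:cond}.
\end{Hone}

\begin{example}
Suppose that $d_{\rm cc}(\ETA_t,\ETA_{t+\delta})=o\big(\sqrt{\delta\log\log(1/\delta)}\big)$ uniformly in $t$. Since $p>2$, the function $\delta^{-1}(\delta\log\log(1/\delta))^{p/2}$ increases near $0$, so $\|\ETA\|_{[t,t+\delta]}$ obeys the same bound. Hence (H1) holds. This includes all $1/2$-H\"older rough paths, and in particular all paths with H\"older exponent above $1/2$.
\end{example}

Keeping a single term in \eqref{e:cond}, we find that for small $\delta$,
\begin{equation}\label{e:mod}
\eps(J)^2\lesssim\delta\log(1/\delta)\log\log(1/\delta)\quad\text{whenever }|J|\le\delta.
\end{equation}
Let $T_*$ be the infimum of those $t_0\ge0$ for which a classical solution exists on $[t_0,T]$. By Lemma~\ref{lem:local} and Proposition~\ref{prop:unique}, $T_*<T$ and these solutions define one function $u$ on $(T_*,T]$. Our aim is to bound $u$ in $C_b^1$. Below, $(X,Y,Z)$ is always a solution given by Lemma~\ref{lem:exist}. In particular, $Z$ is bounded and the stochastic integrals are martingales.

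\subsection{A uniform bound}

\begin{lemma}\label{lem:sup}
Under (H1), $u$ is bounded on $(T_*,T]\times\R^d$.
\end{lemma}

\begin{proof}
Put $\mathfrak m(t):=(1+\|u(t)\|_\infty^2)^{1/2}$. Let $J=[t,s]$ and $\eps=\eps(J)$, and assume that $\eps\sup_J\mathfrak m\le c_1$ for a small constant $c_1\le1$. Start $(X,Y,Z)$ at $(t,x)$ and set $\tilde Y_r:=\Phi^2_{r,s}(U_r)$. By \eqref{e:basic}, the drift of $1+|\tilde Y|^2$ is at least
\[
\tfrac12|Z|^2-C\eps^2-C|\tilde Y|\big(1+|\tilde Y|+|Z|+\eps|Z|^2\big)\ge-C(1+|\tilde Y|^2).
\]
Since $\tilde Y_s=Y_s$ and $|\tilde Y_t-Y_t|\le\eps$, we obtain
\begin{equation}\label{e:step}
\mathfrak m(t)\le e^{C(s-t)}\mathfrak m(s)+\eps.
\end{equation}

Suppose that $\mathfrak m$ is unbounded. For large $n$, let $s_n$ be the largest time at which $\mathfrak m=2^n$, and let $l_n:=s_n-s_{n+1}$. Then $\sum l_n\le T$, and $\mathfrak m\le2^{n+1}$ on $[s_{n+1},T]$. By \eqref{e:mod}, there is $c>0$ such that, for large $n$, intervals of length at most $\delta_n:=c4^{-n}/(n\log n)$ satisfy $\eps\le c_12^{-n-1}$. Iterating \eqref{e:step} over $[s_{n+1},s_n]$ gives
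\[
2^{n+1}\le e^{Cl_n}\big(2^n+(1+l_n/\delta_n)2^{-n}\big).
\]
As $l_n\to0$, this implies $l_n\ge c/(2n\log n)$ for large $n$, which contradicts $\sum l_n\le T$.
\end{proof}

For the rest of this section, constants may also depend on $\sup|u|$.

\subsection{Decay of the oscillation}
The next estimate is the main step. It does not require $J$ to be short for $u$.

\begin{proposition}\label{prop:osc}
There are constants $\Lambda\ge10$ and $C_*$ such that the following holds. Let $J=[t_0,t_0+r^2]\subset(T_*,T]$, and suppose that $\eps(J)\le Kr$ for some $K\ge1$. Then, for every $x_0\in\R^d$,
\begin{equation}\label{e:osc}
\rad u\big(Q_{r/2}(t_0,x_0)\big)\le\big(1-e^{-C_*K^2}\big)\rad u\big(J\times B_{\Lambda Kr}(x_0)\big)+Kr.
\end{equation}
\end{proposition}

\begin{proof}
Let $B_R(y_0)$ be a smallest ball containing $u(J\times B_{\Lambda Kr}(x_0))$, so that $R\le\sup|u|$. Put
\[
\eps:=Kr,\qquad\kappa:=8e^{-C_*K^2},\qquad\vartheta:=\Lambda K\kappa^{1/4},\qquad t_2:=t_0+r^2.
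\]
We will choose first $\Lambda$ and then $C_*$. Implicit constants are independent of $\Lambda$, $C_*$ and $K$. If $\eps>\kappa R$, the right-hand side of \eqref{e:osc} exceeds $R$ and there is nothing to prove. We may therefore assume that
\begin{equation}\label{e:small}
r\le\eps\le\kappa R.
\end{equation}
For large $C_*$, the numbers $\kappa,\vartheta,\eps$ are then as small as we wish, uniformly in $K\ge1$.

Call $y_1$ an \emph{outer value} if $y_1=u(t_1,x_1)$ for some $(t_1,x_1)\in Q_{r/2}(t_0,x_0)$ and $|y_1-y_0|\ge(1-\kappa)R$. Fix such a value, start $(X,Y,Z)$ at $(t_1,x_1)$, and set
\[
(\tilde X_t,\tilde Y_t):=\Phi_{t,t_0}(X_t,Y_t),\qquad\tau:=\inf\{t\ge t_1:|X_t-x_0|\ge\Lambda Kr\}\wedge t_2.
\]

\textbf{Step 1.} We show that $Y$ is nearly constant. On $[t_1,\tau]$ we have $|\tilde Y-y_0|\le(1+\kappa)R$, while $|\tilde Y_{t_1}-y_0|\ge(1-2\kappa)R$. By \eqref{e:basic}, the drift of $|\tilde Y-y_0|^2$ is at least
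\[
\tfrac12|Z|^2-C\eps^2-CR(1+|Z|+\eps|Z|^2)\ge\tfrac14|Z|^2-CR.
\]
Together with \eqref{e:small}, this gives
\begin{equation}\label{e:Z}
\E\int_{t_1}^\tau|Z_t|^2dt\lesssim\kappa R^2+Rr^2\lesssim\kappa R^2.
\end{equation}
Doob's inequality and \eqref{e:basic} then yield
\begin{equation}\label{e:Y}
\E\sup_{[t_1,\tau]}|Y-y_1|\lesssim\eps+\Big(\E\int_{t_1}^\tau(\eps^2+|Z_t|^2)dt\Big)^{1/2}+\E\int_{t_1}^\tau(1+|Z_t|^2)dt\lesssim\sqrt\kappa\,R.
\end{equation}

\textbf{Step 2.} We compare $\tilde X$ with a Brownian motion. Let $\sigma_1:=\sigma(t_1,x_1,y_1)$ and
\[
\xi_t:=\tilde X_{t\wedge\tau}+\sigma_1(W_t-W_{t\wedge\tau}),\qquad t\in[t_1,t_2].
\]
Write $d\xi=\beta\,dt+\gamma\,dW$. After $\tau$ we have $\beta=0$ and $\gamma=\sigma_1$. Before $\tau$, \eqref{e:basic} and the Lipschitz continuity of $\sigma$ give
\[
|\beta|\lesssim1+|Z|+\eps|Z|^2,\qquad|\gamma-\sigma_1|\lesssim\Lambda\eps+\eps|Z|+|Y-y_1|.
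\]
Since $|Y-y_1|\le2R$ before $\tau$, it follows from \eqref{e:small}--\eqref{e:Y} that
\begin{equation}\label{e:char}
\begin{aligned}
\E\int_{t_1}^{t_2}|\beta|dt&\lesssim r(\kappa+\sqrt\kappa+K\kappa)\lesssim r\vartheta,\\
\E\int_{t_1}^{t_2}|\gamma-\sigma_1|^2dt&\lesssim r^2(\Lambda^2\kappa^2+K^2\kappa+\sqrt\kappa)\lesssim r^2\vartheta^2.
\end{aligned}
\end{equation}
In particular, $\E\int_{t_1}^{t_2}|\gamma\gamma^\top-\sigma_1\sigma_1^\top|dt\lesssim r^2\vartheta$ and $\E\sup_t|\xi_t-\xi_{t_1}-\sigma_1(W_t-W_{t_1})|\lesssim r\vartheta$.

On $\{\tau<t_2\}$ we have $|\xi_\tau-\xi_{t_1}|\ge\Lambda Kr-2\eps-r/2\ge\Lambda Kr/2+r$. The Gaussian tail bound and Markov's inequality therefore give
\begin{equation}\label{e:exit}
\mathbb P(\tau<t_2)\lesssim e^{-c\Lambda^2K^2}+\vartheta.
\end{equation}

\textbf{Step 3.} We show that $u$ is close to $y_1$ on a large set. Choose dimensional constants $c_2>0$ and $m\ge1$ with $(1+2c_2)^d\le9/8$ and $(1+1/m)^d\le9/8$. We may assume that $\eps\le c_2$. Define the compact set
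\[
\mathcal G(y_1):=\big\{(t,x)\in J\times B_{\Lambda Kr}(x_0):\ |u(t,x)-y_1|\le R/4,\ \eps|Du(t,x)|\le c_2\big\}
\]
and the continuous map $\Pi(t,x):=\big(t,\Phi^1_{t,t_0}(x,u(t,x))\big)$, which need not be injective. Ellipticity gives $|Du(t,X_t)|\lesssim|Z_t|$. Hence, by \eqref{e:Z} and \eqref{e:Y},
\[
\E\int_{t_1}^\tau\mathbf 1_{\{(t,X_t)\notin\mathcal G(y_1)\}}dt\lesssim r^2\sqrt\kappa+\eps^2\kappa\lesssim r^2\vartheta.
\]
Since $(t,\xi_t)=\Pi(t,X_t)$ for $t\le\tau$, we deduce from \eqref{e:exit} that
\begin{equation}\label{e:bad}
\E\int_{t_1}^{t_2}\mathbf 1_{\{(t,\xi_t)\notin\Pi(\mathcal G(y_1))\}}dt\lesssim r^2\big(e^{-c\Lambda^2K^2}+\vartheta\big).
\end{equation}

Consider the following cylinders, which do not depend on $y_1$:
\[
\mathcal D:=[t_0+r^2/2,t_2]\times B_{mKr}(x_0),\qquad\mathcal D':=[t_0+r^2/2,t_2]\times B_{(m+1)Kr}(x_0).
\]
For $(t,x)\in\mathcal D$ we have $r^2/4\le t-t_1\le r^2$ and $|x-\xi_{t_1}|\le(m+2)Kr$. So the density of $\xi_{t_1}+\sigma_1(W_t-W_{t_1})$ is at least $cr^{-d}e^{-CK^2}$ on $\mathcal D$. Apply Lemma~\ref{lem:occ} to $\Gamma=\mathcal D\setminus\Pi(\mathcal G(y_1))$. By \eqref{e:char}, \eqref{e:bad} and $|\mathcal D|\ge cr^{d+2}$,
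\[
|\mathcal D\setminus\Pi(\mathcal G(y_1))|\le Ce^{CK^2}\big(e^{-c\Lambda^2K^2}+\vartheta\big)|\mathcal D|.
\]
Now fix $\Lambda$, and then $C_*$, so that the right-hand side is at most $|\mathcal D|/8$ for all $K\ge1$.

The map $\Pi$ moves points by at most $Kr$, so $\Pi^{-1}(\mathcal D)\subset\mathcal D'$. On $\mathcal G(y_1)$, its spatial Jacobian has absolute value at most $(1+\eps+\eps|Du|)^d\le9/8$. The area formula on each time slice gives
\begin{equation}\label{e:half}
|\mathcal G(y_1)\cap\mathcal D'|\ge\tfrac89\,|\Pi(\mathcal G(y_1))\cap\mathcal D|\ge\tfrac79|\mathcal D|\ge\tfrac{56}{81}|\mathcal D'|>\tfrac12|\mathcal D'|.
\end{equation}

\textbf{Step 4.} We shrink the ball. If there is no outer value, \eqref{e:osc} is immediate. Otherwise fix one, $y_1$, and put $y_0':=y_0+\frac\kappa2(y_1-y_0)$. Let $y\in u(Q_{r/2}(t_0,x_0))$. If $y$ is not an outer value, then $|y-y_0'|\le(1-\kappa/2)R$.

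If $y$ is an outer value, then $\mathcal G(y)$ and $\mathcal G(y_1)$ intersect by \eqref{e:half}, so $|y-y_1|\le R/2$. Consequently,
\[
(y-y_0)\cdot(y_1-y_0)\ge\big((1-\kappa)^2-\tfrac18\big)R^2\ge\tfrac12R^2,
\]
and $|y-y_0'|^2\le(1-\kappa/2+\kappa^2/4)R^2\le(1-\kappa/8)^2R^2$. In both cases $|y-y_0'|\le(1-e^{-C_*K^2})R$.
\end{proof}

\begin{corollary}\label{cor:mod}
Assume (H1) and let $T_1\in(T_*,T)$. There are $r_0,C>0$ such that, for $t_0\in(T_*,T_1]$, $x_0\in\R^d$ and $r\le r_0$,
\[
|u(t,x)-u(t_0,x_0)|\le C|\log r|^{-2}\quad\text{on }Q_r(t_0,x_0).
\]
\end{corollary}

\begin{proof}
For $4^{-k}\le T-T_1$ let $\omega_k:=\rad u(Q_{2^{-k}}(t_0,x_0))$, which is non-increasing in $k$. Put $K_k:=1\vee2^k\eps([t_0,t_0+4^{-k}])$. By (H1) and \eqref{e:eps},
\[
\sum_{k=1}^nK_k^2\le\nu_n\,n\log n,
\]
where $\nu_n\to0$ does not depend on $t_0$. Fix a large $n$, and set $K:=(4\nu_n\log n)^{1/2}\ge2$ and $j:=\lceil\log_2(\Lambda K)\rceil\lesssim\log n$. At most $n/4$ indices $k\le n$ have $K_k>K$. Hence we can choose at least $cn/\log n$ indices in $[n/2,n-1]$ with $K_k\le K$ and with mutual distances at least $j+1$. For each of them, Proposition~\ref{prop:osc} gives
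\[
\omega_{k+1}\le\big(1-n^{-4C_*\nu_n}\big)\omega_{k-j}+K2^{-k}.
\]
For large $n$ we have $4C_*\nu_n\le1/4$. Chaining these inequalities, we get
\[
\omega_n\lesssim\exp\big(-cn^{3/4}/\log n\big)+nK2^{-n/2}\lesssim n^{-2}.\qedhere
\]
\end{proof}

\subsection{The gradient estimate and well-posedness}

\begin{proposition}\label{prop:grad}
Under (H1), $Du$ is bounded on $(T_*,T]\times\R^d$.
\end{proposition}

\begin{proof}
Suppose not, and fix $T_1\in(T_*,T)$. There are times $t_0\in(T_*,T_1]$ for which
\[
L:=\|Du(t_0)\|_\infty=\max_{t\in[t_0,T]}\|Du(t)\|_\infty
\]
is arbitrarily large. Put $\ell:=\log L$, $r:=L^{-1}\ell^{-3/2}$ and $J:=[t_0,t_0+r^2]$. By \eqref{e:mod}, $\eps:=\eps(J)\lesssim r\ell$, so $\eps(1+L)\lesssim\ell^{-1/2}$. Thus $J$ is short for $u$. By Lemma~\ref{lem:exist}, the transform $v$ based at $t_0$ solves \eqref{e:v}, and $|Dv|\lesssim L$.

Fix $x_0$. If $(t,\tilde x)\in Q_r(t_0,x_0)$, then $|\pi_t^{-1}(\tilde x)-x_0|\le r+\eps$. Corollary~\ref{cor:mod} gives
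\[
|v(t,\tilde x)-v(t_0,x_0)|\lesssim\eps+|\log(r+\eps)|^{-2}\lesssim\ell^{-2}.
\]
On $Q_1(0,0)$ define $w(t,x):=(rL)^{-1}\big(v(t_0+r^2t,x_0+rx)-v(t_0,x_0)\big)$, and rescale the argument of $A$ in the same way. By \eqref{e:AF},
\[
|w|\lesssim\ell^{-1/2},\qquad|\partial_tw+A:D^2w|\lesssim rL=\ell^{-3/2},\qquad\big|A-\tfrac12a(t_0,x_0,u(t_0,x_0))\big|\lesssim\ell^{-1/2}.
\]
For large $L$, estimate (L1) applies to each component and yields $L^{-1}|Du(t_0,x_0)|=|Dw(0,0)|\lesssim\ell^{-1/2}$. Taking the supremum over $x_0$ gives $1\lesssim\ell^{-1/2}$, a contradiction.
\end{proof}

We can now state the main result.

\begin{theorem}\label{thm:main}
Assume (H0) and (H1), and let $T,d,N,M$ be arbitrary. Then \eqref{e:PDE} has a unique classical solution $u$ on $[0,T]$. For every $(t_0,x)\in[0,T]\times\R^d$, FBSDE \eqref{e:FBSDE} has a unique solution in the sense of Definition~\ref{def:FBSDE}. This solution satisfies \eqref{e:FK}; in particular, $Z$ is bounded.
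\end{theorem}

\begin{proof}
By Lemma~\ref{lem:sup} and Propositions~\ref{prop:grad} and~\ref{prop:cont}, $u(t)$ is bounded in $C_b^{5/2}$ for $t\in(T_*,T]$. Hence Lemma~\ref{lem:local} extends $u$ from any $s>T_*$ to $[(s-\delta)^+,T]$, with $\delta$ independent of $s$. It follows that $T_*=0$ and that $u$ exists on $[0,T]$. The other assertions follow from Lemma~\ref{lem:exist} and Proposition~\ref{prop:unique}.
\end{proof}

\begin{remark}
For $h=g=0$, the H\"older estimate in \cite{Del03} treats $a(t,x,u(t,x))$ as a measurable coefficient and uses Krylov--Safonov theory. That approach is not directly available for $\tilde X$, whose diffusion may degenerate. In Proposition~\ref{prop:osc} we only follow solutions started at outer values. Along these, both $\sigma(t,X,Y)$ and $h(X,Y)$ are nearly constant, and estimates for the heat equation suffice.
\end{remark}

\section{Dependence on the driver}\label{sec:driver}

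\subsection{Stability}
In the next theorem the approximating drivers need not satisfy (H1).

\begin{theorem}\label{thm:stab}
Assume (H0) and (H1). Let $\ETA^n$ be weakly geometric rough paths converging to $\ETA$ in the $1/p$-H\"older rough path metric. For large $n$, equation \eqref{e:PDE} driven by $\ETA^n$ has a classical solution $u^n$ on $[0,T]$, and $\sup_t\|u^n(t)-u(t)\|_{C_b^2}\to0$. The corresponding solutions \eqref{e:FK} of the FBSDE converge uniformly in probability.
\end{theorem}

\begin{proof}
Let $L:=1+\sup_t\|u(t)\|_{C_b^1}$. Let $t_n$ be the infimum of the times $t$ such that $u^n$ exists on $[t,T]$ with $C_b^1$ norm at most $L$. The results of Section~\ref{sec:local} hold uniformly in $n$. Hence $u^n$ is bounded in $C_b^{5/2}$ on $[t_n,T]$, uniformly in $n$, and $\|u^n(t_n)\|_{C_b^1}=L$ if $t_n>0$.

Partition $[0,T]$ into small intervals depending only on $L$. On the part of each interval lying in $[t_n,T]$, let $v^n$ and $v$ be the transforms based at the right endpoint, and put $w:=v^n-v$. The coefficient functions in \eqref{e:v} converge uniformly for bounded $(v,P)$, and $D^2v$ is bounded. Thus
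\[
|\partial_tw+A^n:D^2w|\le C(|w|+|Dw|)+o(1),
\]
where $A^n=A^n(t,x,v^n,Dv^n)$ is bounded and uniformly elliptic. It follows that
\[
(\partial_t+A^n:D^2)|w|^2\ge-C|w|^2-o(1).
\]
The maximum principle and backward induction over the partition give $\sup_{[t_n,T]}\|u^n-u\|_\infty\to0$. By interpolation the convergence holds in $C_b^2$, so $t_n=0$ for large $n$. The last assertion follows from the stability of the Lipschitz equations in Lemma~\ref{lem:exist}.
\end{proof}

\subsection{Optimality of Assumption (H1)}
The driver below is absolutely continuous, so the example does not depend on how rough integrals are interpreted.

\begin{proposition}\label{prop:sharp}
There are data satisfying (H0), with $d=N=M=1$, such that the left-hand side of \eqref{e:cond} is $O(n\log n)$ and \eqref{e:FBSDE} has at least two solutions for $(t_0,x)=(0,0)$.
\end{proposition}

\begin{proof}
Take $b=f=g=0$, $\sigma=1$, and an odd $h\in C_b^\infty$ with $h(y)=y$ on $[-1,1]$. Set
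\[
T:=e^{-12},\qquad\varrho(t):=\sqrt{t^{-1}\log\log(1/t)},\qquad\eta_t:=4\int_0^t\varrho(s)ds,\qquad\varphi(x):=\tanh(\varrho(T)x).
\]
Since $\varrho$ decreases, $0\le\eta_{t+\delta}-\eta_t\le\eta_\delta\lesssim\sqrt{\delta\log\log(1/\delta)}$ for $\delta\le T$. This gives the bound $O(n\log n)$. The driver is smooth away from $0$. Theorem~\ref{thm:main} thus provides a solution on $(0,T]$ of
\[
\partial_tu+\tfrac12\partial_x^2u+4\varrho\,u\,\partial_xu=0,\qquad u(T)=\varphi.
\]
Here $|u|\le1$ because $Y$ is a martingale, and $u$ is odd in $x$ by uniqueness.

Let $m(t):=\frac12+6/\log(1/t)\in(\frac12,1]$ and $\psi(t,x):=m(t)\tanh(\varrho(t)x)$. For $\xi=\varrho x>0$,
\[
\frac{\partial_t\psi+\frac12\partial_x^2\psi+4\varrho\psi\partial_x\psi}{\tanh\xi}=m'+\frac m{\cosh^2\xi}\Big((4m-1)\varrho^2+\frac{\varrho'}\varrho\,\xi\coth\xi\Big).
\]
We have $-\varrho'/\varrho\le1/t$, $\xi\coth\xi\le1+\xi$ and $\sup_yye^{-2y}=1/(2e)$. Hence the right-hand side is at least
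\[
m'-\frac{4e^{-2\xi}}t\big(1+\xi-\log\log(1/t)\big)^+\ge\frac{6-2e}{t\log^2(1/t)}>0.
\]
Moreover, $\psi=u$ at $t=T$ and at $x=0$. The maximum principle on $[t,T]\times[0,\infty)$ gives $u(t,x)\ge\psi(t,x)$ for $t>0$ and $x\ge0$.

Solutions started at $(0,x)$ correspond, through $\zeta=X_T$ and $Y_t=\E_t[\varphi(\zeta)]$, to fixed points of
\[
\mathcal T_x\zeta:=x+W_T+\int_0^T\E_s[\varphi(\zeta)]\dot\eta_sds.
\]
This map is non-decreasing in $\zeta$ and $x$. Its iterates starting from $x+W_T+\eta_T$ decrease, and by dominated convergence their limit $\zeta^x$ is a fixed point. Since $\zeta^x$ is non-decreasing in $x$, the limit $\zeta^+:=\lim_{x\downarrow0}\zeta^x$ is a fixed point of $\mathcal T_0$.

For $x>0$, Proposition~\ref{prop:unique} gives $Y_t=u(t,X_t)$ for all $t>0$. As $t\downarrow0$ we have $X_t\to x$ and $\varrho(t)\to\infty$, so $\E\varphi(\zeta^x)=Y_0\ge\frac12$. Thus $\zeta^+$ defines a solution from $(0,0)$ with $Y_0\ge\frac12$. The symmetry $(W,X,Y)\mapsto(-W,-X,-Y)$ gives another one with $Y_0\le-\frac12$.
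\end{proof}

\section{An application to SPDEs with solution-dependent transport noise}\label{sec:SPDE}

Let $B$ be an $M$-dimensional Brownian motion on a second probability space, and let $\mathbf B$ be its Stratonovich lift. With $\ETA=\mathbf B$, \eqref{e:PDE} is the pathwise form of the system
\begin{equation}\label{e:SPDE}
-du=\Big[\tfrac12a(t,x,u):D^2u+Du\,b+f\Big]dt+\big[Du\,h(x,u)+g(x,u)\big]\circ dB,\qquad u(T)=\varphi.
\end{equation}
Brownian paths have a worse uniform modulus of continuity than the driver in Proposition~\ref{prop:sharp}. They satisfy (H1) because of the averaging over scales in \eqref{e:cond}.

\begin{lemma}\label{lem:BM}
For $\ETA=\mathbf B$, the left-hand side of \eqref{e:cond} is almost surely $O(n)$.
\end{lemma}

\begin{proof}
We may let $B$ run beyond $T$. Fix $n$ and $t\in4^{-n}\mathbb Z\cap[0,T]$, and put
\[
\xi_j:=2^j\|\mathbf B\|_{[t+4^{-j-1},t+4^{-j}]}\quad(0\le j<n),\qquad\xi_n:=2^n\|\mathbf B\|_{[t,t+4^{-n}]}.
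\]
These variables are independent. By scaling and the Gaussian tail of $\|\mathbf B\|_{[0,1]}$ \cite[Chapter 13]{FV}, there is $c>0$ with $\E e^{c\xi_j^2}\le2$. Subadditivity gives $2^k\|\mathbf B\|_{[t,t+4^{-k}]}\le\sum_{j=k}^n2^{k-j}\xi_j$. By Young's convolution inequality,
\[
\sum_{k=0}^n4^k\|\mathbf B\|^2_{[t,t+4^{-k}]}\le4\sum_{j=0}^n\xi_j^2.
\]
For large $C$, we have $\mathbb P(\sum_j\xi_j^2>Cn)\le2^{n+1}e^{-cCn}\le8^{-n}$. There are $O(4^n)$ grid points, so the Borel--Cantelli lemma gives the bound $O(n)$ uniformly over the grid. For general $t$, let $t'\le t$ be the nearest grid point, and use $[t,t+4^{-k}]\subset[t',t'+4^{-k+1}]$ for $1\le k\le n$.
\end{proof}

\begin{corollary}
Outside a null set of paths of $B$, the following holds for all $b,f,\sigma,h,g,\varphi$ as in (H0). The system \eqref{e:SPDE} has a unique classical solution $u$ on $[0,T]$, and \eqref{e:FBSDE} driven by $\mathbf B$ has a unique solution, given by \eqref{e:FK}. If $u^n$ solves \eqref{e:PDE} driven by the $n$-th dyadic piecewise linear approximation of $B$, then $\sup_t\|u^n(t)-u(t)\|_{C_b^2}\to0$.
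\end{corollary}

\begin{proof}
The lifts of these approximations converge almost surely to $\mathbf B$ in the $1/p$-H\"older metric \cite[Chapter 13]{FV}. Apply Lemma~\ref{lem:BM} and Theorems~\ref{thm:main} and~\ref{thm:stab}.
\end{proof}

\appendix
\section{Linear estimates and an occupation bound}\label{app}

We use three classical facts. In each of them the matrices are symmetric, bounded and uniformly elliptic, and constants depend on these bounds.

\begin{itemize}
\item[(L1)] There is $\theta_0>0$ such that, if $A_0$ is constant, $A$ is continuous and $|A-A_0|\le\theta_0$ on $Q_1=Q_1(0,0)$, then every $w\in C^{1,2}(Q_1)$ satisfies
\[
\|Dw\|_{C^{1/4,1/2}(Q_{1/2})}\lesssim\sup_{Q_1}|w|+\sup_{Q_1}|\partial_tw+A:D^2w|.
\]
This is the interior $W_q^{1,2}$ estimate with $q=2(d+2)$, followed by the parabolic Sobolev embedding \cite[Chapters II and IV]{LSU}.

\item[(L2)] Let $A,F\in C^{1/4,1/2}([s-\delta,s]\times\R^d)$ with $\delta\le1$, and let $\psi\in C_b^{5/2}$. Then $\partial_tv+A:D^2v+F=0$, $v(s)=\psi$, has a unique solution in $C^{5/4,5/2}$, of norm at most $C(\|F\|_{C^{1/4,1/2}}+\|\psi\|_{C_b^{5/2}})$. Here $C$ depends on the H\"older norm of $A$ but not on $\delta$. Likewise, a $C^{1,2}$ solution on $Q_\rho$ satisfies $\|v\|_{C^{5/4,5/2}(Q_{\rho/2})}\le C_\rho(\|F\|_{C^{1/4,1/2}(Q_\rho)}+\sup_{Q_\rho}|v|)$ \cite[Chapters 8 and 9]{Kry}.

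\item[(L3)] Let $P_t$ be the semigroup generated by $A_0:D^2$, with $A_0$ constant. The operator $H\mapsto\int_{-\infty}^t\partial_{ij}P_{t-s}H(s,\cdot)ds$ is of weak type $(1,1)$ on $\R^{1+d}$ \cite{Jon,FR}.
\end{itemize}

The process in the next lemma may degenerate, and its coefficients enter the estimate only in the mean.

\begin{lemma}\label{lem:occ}
Let $d\xi=\beta\,dt+\gamma\,dW$ on $[t_1,t_2]$, where $t_2-t_1\le r^2$, $\xi_{t_1}$ is deterministic, and $\beta,\gamma$ are bounded and progressive. Let $\sigma_1$ be a constant matrix with $a_1:=\sigma_1\sigma_1^\top\ge\lambda I$, and let $q(t,\cdot)$ be the density of $\xi_{t_1}+\sigma_1(W_t-W_{t_1})$. For every bounded Borel set $\Gamma\subset(t_1,t_2]\times\R^d$,
\[
\tfrac12|\Gamma|\inf_\Gamma q\le\E\int_{t_1}^{t_2}\mathbf 1_\Gamma(t,\xi_t)dt+C\,\E\int_{t_1}^{t_2}\big(|\gamma\gamma^\top-a_1|+r|\beta|\big)dt,
\]
where $C$ depends only on $d$, $\lambda$ and a bound for $|\sigma_1|$.
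\end{lemma}

\begin{proof}
Denote the last expectation by $\mathcal E$. By inner regularity we may assume that $\Gamma$ is compact and nonempty, so that $q_0:=\inf_\Gamma q>0$. Let $\chi_\delta\ge0$ be a mollifier supported in $B_\delta(0)$, and put
\[
(n^\delta,\beta^\delta,H^\delta)(t,x):=\E\big[\chi_\delta(x-\xi_t)\,(1,\ \beta_t,\ \gamma_t\gamma_t^\top-a_1)\big].
\]
Then $\|H^\delta\|_{L^1}+r\|\beta^\delta\|_{L^1}\le\mathcal E$. Let $P_t$ be generated by $\frac12a_1:D^2$. The formulas of It\^o and Duhamel give
\[
n^\delta(t)-\chi_\delta*q(t)=\frac12\sum_{i,j}\int_{t_1}^t\partial_{ij}P_{t-s}H^\delta_{ij}(s)ds-\int_{t_1}^t\operatorname{div}P_{t-s}\beta^\delta(s)ds.
\]
The first term is controlled by (L3). The second has $L^1$ norm at most $Cr\|\beta^\delta\|_{L^1}$, because $\|DP_t\|_{L^1\to L^1}\lesssim t^{-1/2}$. Therefore
\[
\big|\{|n^\delta-\chi_\delta*q|>q_0/4\}\big|\le C\mathcal E/q_0.
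\]
For small $\delta$ we have $\chi_\delta*q\ge3q_0/4$ on $\Gamma$. Since $n^\delta\ge0$, it follows that $\int_\Gamma n^\delta\ge\frac12q_0|\Gamma|-C\mathcal E$. On the other hand, if $\Gamma_t$ denotes the time slice of $\Gamma$, then
\[
\int_\Gamma n^\delta\le\E\int_{t_1}^{t_2}\mathbf 1_{\{\operatorname{dist}(\xi_t,\Gamma_t)\le\delta\}}dt.
\]
The slices are closed, so letting $\delta\downarrow0$ proves the lemma.
\end{proof}

\end{document}
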